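\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{keythm}{Theorem}
\renewcommand{\thekeythm}{\Alph{keythm}}
\newtheorem{keycor}[keythm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\ab}{\mathrm{ab}}

\title{Products of normal Engel subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the product of two normal Engel subgroups need not be an Engel group.
This answers a question of Kemkhadze from the first issue of the Kourovka Notebook (Problem 1.40).
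The two factors can be power subgroups: if $m,n>1$ are coprime and have no small prime factors, then there is a two-generator periodic group $G$ such that $G^m$ and $G^n$ are Engel but $G$ is not.
There are also counterexamples among $p$-groups for all large $p$.
Our groups are direct limits of hyperbolic groups, with the Engel relations imposed one at a time by Dehn filling.
\end{abstract}

\maketitle

\section{Introduction}

Which forms of nilpotency pass from two normal subgroups to their product?
Nilpotency itself does, by Fitting's Theorem, and so does local nilpotency, by the Hirsch--Plotkin Theorem \cite[5.2.8, 12.1.2]{robinson}.
We show that the Engel condition does not.

Put $E_0(u,v)=u$ and $E_{k+1}(u,v)=[E_k(u,v),v]$.
An element $v$ of a group $G$ is \emph{left Engel} if for each $u\in G$ there is a $k$ with $E_k(u,v)=1$.
The group is \emph{Engel}, or a \emph{nilgroup}, if all its elements are left Engel.
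In 1965 Kemkhadze asked whether a product of two normal nilsubgroups is a nilgroup.
The question is listed as unsolved in the current edition of the Kourovka Notebook \cite[Problem 1.40]{kourovka}.

We take our two subgroups from work of Gardam \cite{gardam}.
For coprime $m$ and $n$, every group is the product of its normal subgroups $G^m=\gen{g^m:g\in G}$ and $G^n$, so theorems about normal products become theorems about power subgroups.
Gardam combined this with a reduction to finite quotients to show that $G$ lies in a locally nilpotent variety as soon as $G^m$ and $G^n$ do.
In particular the law $E_k$ passes from $G^m$ and $G^n$ to $G$ when $k\le4$.
We use the same factorization in the opposite direction.

\begin{keythm}\label{thm:power}
There is a constant $p_0$ with the following property.
If $m,n>1$ are coprime and have no prime factor less than $p_0$, then there is a two-generator periodic group $G$ such that $G^m$ and $G^n$ are Engel but $G$ is not.
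\end{keythm}

\begin{keycor}\label{cor:product}
The product of two normal Engel subgroups need not be Engel.
Moreover, for each prime $p\ge p_0$ there is a two-generator $p$-group that is not Engel but is the product of two normal Engel subgroups of index $p$.
\end{keycor}

The closest earlier results concern elements.
Bludov constructed a $2$-group that is generated by left Engel elements but is not Engel (see \cite[Theorem 3.4]{abdollahi} and \cite{nocetortora}).
Bartholdi \cite{bartholdi} showed that the Grigorchuk group is such a group, and Abdollahi and Khosravi \cite{ak} considered subgroups of free Burnside groups of even exponent.
All these examples rest on the fact that an involution in a $2$-group is left Engel.
For Kemkhadze's question we need every element of two normal subgroups to be Engel.

The advantage of power subgroups is that their elements can be told apart from a generator by looking in the abelianization.
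Both results above follow in this way from the next theorem.

\begin{keythm}\label{thm:main}
Let $L>1$ have no prime factor less than $p_0$.
Let $F=\gen{g}*\gen{h}\cong\Z_L*\Z_L$, with abelianization $\pi\colon F\to\Z_L^2$, and let $1\ne f\in F$.
There is a quotient $G$ of $F$, through which $\pi$ factors and in which $f\neq1$, such that
\begin{enumerate}
\item the order of every element of $G$ divides a power of $L$;
\item every $v\in G$ with $\pi(g)\notin\gen{\pi(v)}$ is left Engel;
\item $g$ is not left Engel.
\end{enumerate}
\end{keythm}

The classical Engel groups that are not locally nilpotent are those of Golod \cite{golod}, and they are residually finite.
Gardam's argument applies to the finite quotients of our groups, and it shows that these can be far from residually finite.

\begin{keycor}\label{cor:simple}
There is an infinite finitely generated simple group that is periodic and Engel.
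\end{keycor}

The $k$-Engel groups announced by Juh\'asz and Rips (see \cite{gardam}) would also lead to simple Engel groups.
We make no use of that announcement, and we do not settle Gardam's question about the law $E_k$ for fixed $k$.

Building periodic groups as limits of hyperbolic groups is an idea of Gromov and Ol'shanskii \cite{olshanskii}.
We use the Dehn filling theorem of Osin \cite{osin07} and Groves--Manning \cite{gm}, limiting actions on trees as in Paulin \cite{paulin}, and polygons of groups in the sense of Gersten and Stallings \cite{stallings}.
There are two new difficulties.
Engel words overlap themselves too much to be small cancellation relators.
Also, if a sequence $E_k(u,v)$ ever becomes periodic, then it can only be killed by killing all its terms, so we must never create such a sequence.

Section~\ref{sec:basic} describes Engel commutators as an orbit and studies that orbit in trees and hyperbolic spaces.
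In Section~\ref{sec:hull} we find the subgroup along which to fill, and in Section~\ref{sec:models} the quotient with which to fill it.
Section~\ref{sec:filling} shows that the process can be repeated, and Section~\ref{sec:proofs} deduces the results above.
Some questions are collected in Section~\ref{sec:problems}.

\section{Basic notions}\label{sec:basic}

\textbf{Notation.}
Our conventions are $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$.
A subgroup $M\le H$ is \emph{almost malnormal} if $M\cap M^x$ is finite for all $x\notin M$.
In a metric space, $(x\cdot x')_o$ is the Gromov product and $\ell(v)$ is the stable translation length of an isometry $v$.
The \emph{joint displacement} of two isometries is
\[
\lambda(v,y)=\inf_x\max\{d(x,vx),d(x,yx)\}.
\]

\subsection{Engel orbits}

\begin{defn}
Given elements $v,y$ of a group, put $y_0=y$ and $y_{j+1}=y_jvy_j^{-1}$.
The \emph{orbit} of $(v,y)$ is the sequence of pairs $(v,y_j)$.
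It \emph{terminates} if $y_j=v$ for some $j$, or equivalently if some $y_j$ commutes with $v$.
It is \emph{bounded} if its pairs fall into finitely many classes under simultaneous conjugation.
It \emph{enters} a subgroup if that subgroup contains one, and hence all later, pairs.
\end{defn}

Discarding initial terms changes none of these properties, so we may always assume that $y$ is conjugate to $v$.
We use subscripts in the same way for pairs called $(a,b)$ or $(g,h)$.

\begin{lem}\label{lem:engel}
If $y=v^u$, then $E_{j+1}(u,v)=1$ if and only if $y_j=v$.
\end{lem}

\begin{proof}
Let $x_j=v^{E_j(u,v)}$.
Then $E_{j+1}(u,v)=x_j^{-1}v$, so $x_{j+1}=v^{-1}x_jvx_j^{-1}v$.
By induction $x_j=v^{-j}y_jv^j$.
\end{proof}

We will also need the elements $z_j=v^jy_jv^{2-j}$.
They satisfy
\begin{equation}\label{eq:z}
z_{j+1}=vz_jvz_j^{-1}v.
\end{equation}

\begin{lem}\label{lem:identity}
Let $c_j=z_{j+1}z_j$.
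If a subgroup $P$ contains $z_j,\dots,z_{j+3}$, then $c_j$ and $c_{j+1}$ lie in $P\cap P^v$, and $z_{j+1}^2=c_j\,(vc_jv^{-1})^{-1}\,c_{j+1}$.
\end{lem}

\begin{proof}
By \eqref{eq:z} we have $vz_{j+1}^{-1}v=z_jv^{-1}z_j^{-1}$.
Substituting this in \eqref{eq:z} for $z_{j+2}$ gives $z_{j+2}z_j=vc_jv^{-1}$.
Both assertions follow.
\end{proof}

\begin{defn}
A hyperbolic group is \emph{tame} if it has no involutions and every element that normalizes a finite subgroup centralizes it.
It is \emph{admissible} if it is tame and every bounded orbit in it terminates.
\end{defn}

\begin{lem}\label{lem:tame}
Let $H$ be tame.
\begin{enumerate}
\item Virtually cyclic subgroups of $H$ are abelian. So are finitely generated subgroups with finite derived subgroup.
\item Let $V\le H$ be almost malnormal and admissible. A bounded orbit of $H$ that enters a conjugate of $V$ terminates.
\end{enumerate}
\end{lem}

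\begin{proof}
Finite subgroups normalize themselves, so they are abelian.
An infinite virtually cyclic group without involutions has the form $T\rtimes\Z$ with $T$ finite, and here $T$ is central.
A finitely generated group with finite derived subgroup is virtually abelian, so inside $H$ it is virtually cyclic.

For (2), suppose that the orbit lies in $V$.
If one of its pairs generates a finite group, then the orbit terminates by (1).
Otherwise any element conjugating one pair to another lies in $V$, so the orbit is bounded in $V$.
\end{proof}

\subsection{Orbits in trees}

An isometry \emph{reverses} a non-degenerate arc if it swaps the two endpoints.

\begin{lem}\label{lem:tree}
Let $v,y$ be isometries of an $\mathbb R$-tree with $\ell(v)=\ell(y)=\ell$, and suppose that the numbers $\lambda(v,y_j)$ are bounded.
If $\ell=0$, then $v$ and $y$ have a common fixed point.
If $\ell>0$ and $A$ is the axis of $v$, then one of the following holds:
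\begin{enumerate}
\item[(a)] the axis of some $y_j$ shares a ray with $A$;
\item[(b)] some element of $\gen{v,y}$ reverses an arc of $A$ of length at least $2\ell$;
\item[(c)] some arc of $A$ of length $\ell$ is reversed by $z_j$ for all large $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell=0$.
If $I$ is a non-degenerate bridge from $\Fix v$ to $\Fix y_j$, then $I\cup y_jI$ is the bridge from $\Fix v$ to $\Fix y_{j+1}=y_j\Fix v$.
So a positive distance between the fixed sets would double at every step.

Let $\ell>0$, and suppose that (a) and (b) fail.
Write $A_j$ for the axis of $y_j$, so that $A_{j+1}=y_jA$.
If $d(A,A_j)=D>0$, then $d(A,A_{j+1})=2D+\ell$, which contradicts boundedness.
So $J_j=A\cap A_j$ is an arc, of length $\Delta_j$ say, and $A_{j+1}\cap A_j=y_jJ_j$.
If $\Delta_j<\ell$, then $A_{j+1}$ misses $A$.
If $\Delta_j>\ell$, then $\Delta_{j+1}=\Delta_j-\ell$.
Thus every $\Delta_j$ is a positive multiple of $\ell$, and some $\Delta_j$ equals $\ell$.

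Suppose that $\Delta_j=\ell$, so that $y_j$ maps one endpoint of $J_j$ to the other.
Then $y_j^{-1}J_{j+1}$ and $J_{j+1}$ are arcs of $A$ adjacent to $J_j$ on opposite sides, and $y_j$ maps the first to the second, changing the direction of $A$.
Hence $v^ky_j$ reverses $y_j^{-1}J_{j+1}$ for some $k$.
As (b) fails, $\Delta_{j+1}=\ell$.
Also $y_{j+1}$ and $v$ move in opposite directions along $J_{j+1}$.

For all large $j$ we can therefore write $J_j=[q_j,vq_j]$, where
\[
y_j(vq_j)=q_j,\qquad y_j(v^2q_j)=v^{-1}q_j,\qquad q_{j+1}=v^{-1}q_j.
\]
So $z_j=v^j(y_jv^2)v^{-j}$ swaps $v^jq_j$ and $v^{j-1}q_j$, and these points do not depend on $j$.
\end{proof}

\subsection{Hyperbolic spaces}

Let $X$ be a geodesic $\delta$-hyperbolic space, with $\delta\ge1$.
We write $O(\delta)$ for a quantity bounded by a universal multiple of $\delta$.
We use the following standard facts \cite{cdp,bh}.
\begin{enumerate}
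\item[(H1)] A finite group of isometries moves some point by $O(\delta)$.
\item[(H2)] Let $f$ be an isometry and $p\in[x,x']$. Then $d(p,fp)\le\max\{d(x,fx),d(x',fx')\}+O(\delta)$.
If $d(x,p)\ge d(x,fx)$, then $d(p,fp)\le d(x',fx')+O(\delta)$.
If also $d(x',p)\ge d(x',fx')$ and $f$ is not loxodromic, then $d(p,fp)=O(\delta)$.
\item[(H3)] If $f$ is not loxodromic, then it moves the midpoint of $[x,fx]$ by $O(\delta)$. So $[x,fx]$ and $[x,f^{-1}x]$ are $O(\delta)$-close along their first halves.
\item[(H4)] Quasi-geodesics can be recognized locally. In particular, consider a broken geodesic whose segments are long compared with $\delta$ and with the Gromov products at its corners. It is a quasi-geodesic, and the geodesic joining its ends follows each segment within $O(\delta)$, except for end pieces whose lengths are those products.
\end{enumerate}
Moving from $x$ towards a point that nearly realizes $\lambda(v,y)$ and applying (H2) gives one more.
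\begin{enumerate}
\item[(H5)] If $v$ and $y$ move $x$ by at most $R$, then some point within distance $R$ of $x$ is moved at most $\lambda(v,y)+O(\delta)$ by both.
\end{enumerate}

\begin{lem}\label{lem:ray}
There are universal constants $c,c'$ such that the following holds for isometries $g,h$ of finite order.
If $\lambda(g,h)\ge c'\delta$, then some point $o$ satisfies
\begin{equation}\label{eq:base}
d(o,go)\le c\delta,\qquad (ho\cdot gho)_o\le c\delta,\qquad d(o,ho)\ge c'\delta.
\end{equation}
For any $o$ satisfying \eqref{eq:base}, the points $o_j=h_jo$ satisfy $d(o,o_{j+1})=2d(o,o_j)+O(\delta)$, and $[o,o_n]$ passes within $O(\delta)$ of $o_0,\dots,o_n$.
\end{lem}

\begin{proof}
Among the points that $g$ moves by at most $c\delta$, choose $o$ with $d(o,ho)$ within $1$ of the infimum.
If $(ho\cdot gho)_o$ were large, then by (H2) some point well along the first half of $[o,ho]$ would also be moved at most $c\delta$ by $g$.
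By (H3) that point would be a better choice.

Now assume \eqref{eq:base}, and suppose that the conclusion holds as far as $o_j$.
By (H3), the geodesic $[o,h_j^{-1}o]$ follows $[o,o_0]$ for at least $\frac12d(o,o_0)-O(\delta)$.
If $c'$ is large, it follows from \eqref{eq:base} that $(h_j^{-1}o\cdot gh_j^{-1}o)_o=O(\delta)$.
The constant here depends only on $c$, and not on the inductive hypothesis.
Applying $h_j$ gives $(o\cdot o_{j+1})_{o_j}=O(\delta)$ and $d(o_j,o_{j+1})=d(o,o_j)+O(\delta)$.
Now apply (H4) to $o,o_0,\dots,o_{j+1}$.
\end{proof}

\subsection{Limit trees}

Let tame groups $G_i$ act on $\delta$-hyperbolic spaces $X_i$.
Choose base points $x_i$, numbers $s_i\to\infty$ and a non-principal ultrafilter, to which the words ``almost all'' refer.
The ultralimit of $(X_i,d/s_i,x_i)$ is an $\mathbb R$-tree, which we call a \emph{limit tree}.
It is acted on by the subgroup $G^*$ of the ultraproduct consisting of the $f=(f_i)$ for which $d(x_i,f_ix_i)/s_i$ is bounded, and $\ell(f)=\lim\ell(f_i)/s_i$.
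The group $G^*$ has no involutions, so none of its elements of finite order reverses an arc.

Let $J$ be an arc, and let $\gamma_i$ be geodesics converging to it.
We call $f\in G^*$ \emph{negligible on $J$} if $f_i$ moves by $O(\delta)$ any points of $\gamma_i$ that converge to an interior point of $J$.
When the $X_i$ are $\CAT(-1)$ we require instead that these displacements tend to $0$.
An element that carries an arc into $J$ acts there, at the level of $X_i$ and away from the ends, as a translation or reflection of $\gamma_i$.
The error is $O(\delta)$ in general, and tends to $0$ in the $\CAT(-1)$ case because geodesics converge exponentially.
So the following are negligible on $J$:
\begin{itemize}
\item the square of an element that reverses $J$;
\item the commutator of two elements that fix $J$ pointwise;
\item the commutator of two elements that fix an end, if $J$ lies far enough towards that end.
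\end{itemize}

Our spaces will come with \emph{cusps}.
These form an invariant, possibly empty, family of disjoint open sets whose stabilizers contain no loxodromic elements.
Points outside the cusps are \emph{thick}, and the \emph{depth} of a point is its distance from the thick points.
We require that on a geodesic contained in a cusp, a point at distance at least $r$ from both ends has depth at least $r-\kappa$, where $\kappa$ does not depend on $i$.

An arc $J$ of a limit tree is \emph{cuspidal} if no interior point of $J$ is a limit of thick points.
The interior of $J$ then comes from deep inside a single sequence of cusps $U_i$.
If $f$ maps an interior point of $J$ to an interior point of $J$, then almost every $f_i$ stabilizes $U_i$.
In particular, an arc of length greater than $\ell(f)$ on the axis of $f$ is not cuspidal.
If $J$ is not cuspidal, then the $\gamma_i$ themselves contain thick points converging to an interior point of $J$.

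\begin{defn}
A limit tree is \emph{rigid} if no element of $G^*$ reverses a non-cuspidal arc, and any two hyperbolic elements of $G^*$ whose axes share a ray commute.
\end{defn}

\begin{lem}\label{lem:proper}
Suppose that, for each $r$, the number of elements of $G_i$ moving a given thick point by at most $r$ is bounded independently of $i$ and of the point.
Then every limit tree is rigid, and pointwise stabilizers of non-cuspidal arcs are abelian.
\end{lem}

\begin{proof}
There is a uniform bound on the number of elements that are negligible on a non-cuspidal arc.
If $z$ reverses such an arc, then $z^{2k}$ is negligible for every odd $k$.
So $z$ has finite order, which is impossible.

Let $a,b$ be hyperbolic with axes sharing a ray, or let them both fix a non-cuspidal arc.
Any finitely many commutators of elements of $\gen{a,b}$ are negligible on a common non-cuspidal arc.
So there are only finitely many such commutators.
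The centre of $\gen{a,b}$ then has finite index, and the derived subgroup is finite by Schur's Theorem \cite[10.1.4]{robinson}.
This group is finitely presented, so it maps onto almost every $\gen{a_i,b_i}$.
These are abelian by Lemma~\ref{lem:tame}.
\end{proof}

\begin{lem}\label{lem:long}
Suppose that all limit trees of the sequence are rigid.
Let $(a_i,b_i)$ be pairs of conjugate elements of $G_i$ whose orbits are bounded and do not terminate.
Suppose that $s_i=\max_j\lambda(a_i,b_{i,j})\to\infty$.
Then, after discarding initial terms of each orbit, there is a limit tree in which $a=(a_i)$ is hyperbolic and the elements $z_j=a^jb_ja^{2-j}$, for all large $j$, reverse one cuspidal arc of length $\ell(a)$ on its axis.
The stabilizer $P_i$ of the corresponding cusp contains any given finitely many of these $z_j$, but not $a_i$, for almost all $i$.
\end{lem}

\begin{proof}
Arrange that the maximum is attained at $j=0$.
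Rescale by $s_i$, about a point that $a_i$ and $b_i$ move by at most $s_i+1$.
In the limit $\lambda(a,b)=1$, and $\lambda(a,b_j)\le1$ for every $j$ by (H5).
We apply Lemma~\ref{lem:tree}.
There is no common fixed point, so $a$ is hyperbolic.
Rigidity excludes (b), and it excludes (a) because the orbits do not terminate.
So (c) holds, and the arc is cuspidal by rigidity.
Each of these $z_j$ fixes its midpoint, while $a_i$ is loxodromic.
\end{proof}

\section{Unbounded orbits enter malnormal subgroups}\label{sec:hull}

We begin with the basic case.

\begin{lem}\label{lem:free}
Let $F_0=\gen v*\gen y\cong\Z_d*\Z_d$ with $d\ge3$.
Then $F_k=\gen{v,y_k}$ is the free product $\gen v*\gen{y_k}$, and is almost malnormal in $F_0$.
Its elements of infinite order have cyclically reduced length at least $2^{k+1}$ in $F_0$.
\end{lem}

\begin{proof}
The normal closure $W$ of $v$ is the free product of the groups $\gen{v_r}$, where $v_r=y^rvy^{-r}$ for $r\in\Z_d$.
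We have $F_1=\gen{v_0,v_1}$.
Suppose that $F_1\cap xF_1x^{-1}$ is infinite, where $x=wy^r$ and $w\in W$.
It contains an element of infinite order.
The cyclically reduced form of this element in $W$ involves exactly the factors $0,1$, and also exactly the factors $r,r+1$.
So $r=0$, and then $w\in F_1$ because free factors are malnormal.
Rewriting a cyclically reduced word in $v,y_1$ in terms of $v,y$ doubles its syllable length.
The general case follows by induction.
\end{proof}

The same picture appears in every tame group, up to a finite central subgroup.

\begin{prop}\label{prop:hull}
Let $H$ be tame, let $v,y\in H$ be conjugate elements of finite order, and suppose that their orbit is unbounded.
Then for some $k$ there is a finite subgroup $T$, centralized by $v$ and $y_k$, such that $M=\gen{T,v,y_k}$ is quasiconvex and almost malnormal in $H$, and
\[
M=\gen{T,v}*_T\gen{T,y_k}.
\]
The images of $v$ and $y_k$ in $M/T$ have the same order $d>1$.
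\end{prop}

\begin{proof}
We work in a Cayley graph of $H$, with no cusps.
Choose $j_i$ with $s_i=\lambda(v,y_{j_i})\to\infty$, and form a limit tree based at points that nearly realize $s_i$.
Put $b_k=(y_{j_i+k})_i$, so that $b_{k+1}=b_kvb_k^{-1}$.
The elements $v$ and $b_0$ are elliptic and have no common fixed point.
As in Lemma~\ref{lem:tree}, the bridges $I_k$ from $\Fix v$ to $\Fix b_k$ satisfy $I_{k+1}=I_k\cup b_kI_k$.
Their union is a ray $\rho$.

\emph{Step 1: stabilizers.}
Let $S_k$ be the pointwise stabilizer of $I_k$, which is abelian by Lemma~\ref{lem:proper}.
Let $f\in S_{k+1}$, and suppose that almost every $f_i$ has infinite order.
Both $f$ and $f^{b_k}$ lie in $S_k$, so they commute.
Hence $b_{k,i}$ lies in the maximal virtually cyclic subgroup containing $f_i$, and $b_k$ commutes with $f$.
Each power of $f$ acts along $I_{k+1}$ as a translation with error $O(\delta)$.
As $b_k$ maps the first half of $I_{k+1}$ to the second, changing direction, that translation is by $O(\delta)$.
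So all powers of $f$ are negligible, and $f$ has finite order, a contradiction.
Thus almost every $f_i$ has finite order, and $f$ is negligible by (H2).
It follows that $S_{k+1}$ is finite.

The groups $S_k$ decrease.
After shifting $k$ and rescaling, we may assume that they all equal one finite group $T$, and that $\rho=[0,\infty)$ with $I_k=[0,2^k]$.
Since $T$ fixes $b_kI_k$, it is normalized by each $b_k$, and hence by $v$.
Now $T$ is the ultraproduct of finite subgroups $T_i\le H$, so tameness shows that $T$ is central in $M_k=\gen{T,v,b_k}$.

The element $b_k$ maps $s$ to $2^{k+1}-s$ for $s\in I_k$.
Induction on $k$ therefore gives the following for each $j\ge0$.
\begin{enumerate}
\item[(i)] Each \emph{$j$-block} $[r2^j,(r+1)2^j]$ equals $g_rI_j$ for some $g_r\in M_j$. The element $g_r$ preserves direction if $r$ is even and changes it if $r$ is odd.
\item[(ii)] For each positive multiple $q$ of $2^j$, some $M_0$-conjugate of $v^{\pm1}$ maps $q-s$ to $q+s$ for all $s\in[0,2^j]$.
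\end{enumerate}
By (i), every arc of $\rho$ of length at least $2$ has pointwise stabilizer $T$.
An element that carries such an arc into $\rho$ normalizes $T$.

\emph{Step 2: the ray has no periods.}
We claim that no element $f$ acts as $s\mapsto s+t$, with $t>0$, on an arc of $\rho$ of length at least $6t+12$.
Otherwise choose $j$ with $t+2\le2^j<2t+4$.
The arc contains $[q-2^j,q+2^j]$ for some multiple $q$ of $2^j$.
Let $u$ be the element given by (ii).
Then $fufu^{-1}$ fixes $[q+t,q+2^j]$, so $u$ inverts $f$ modulo $T$.
As $u$ has odd order, $f^2\in T$.
But $f^2$ moves a point of $\rho$.

\emph{Step 3: long overlaps.}
We claim that if $x$ carries an arc of $\rho$ onto an arc $J\subset\rho$ of length at least $1000$, then $x\in M_5$.
The arc $J$ is divided up by the $5$-blocks, which have length $32$, and also by their images under $x$.
Let $t\le16$ be the distance between the two sets of division points.

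Suppose that $t<2$.
Choose $g,g'\in M_5$ such that $gI_5$ and $xg'I_5$ overlap in length $32-t$.
Then $f=g^{-1}xg'$ acts on an arc of $I_5$ of this length, either by reversing it or as a translation by $\pm t$.
In the first case $f^2\in T$, so $f$ has finite order and reverses an arc, which is impossible.
In the second case Step 2 forces $t=0$.
Thus $f\in T$ and $x\in M_5$.

Suppose that $t\ge2$.
By (i), each block in either system, apart from the last two in $J$, is translated by $32\cdot2=64$ by some element.
Two such elements for overlapping blocks agree on an arc of length at least $2$.
They therefore differ by an element of $T$, and agree on all of $\rho$.
So a single element translates an arc of length at least $800$ by $64$.
This contradicts Step 2.

\emph{Step 4: back to $H$.}
Let $k\ge5$, and let $M_{k,i}=\gen{T_i,v,y_{j_i+k}}$.
An element of $\gen{T,v}\setminus T$ fixes the point $0$ but not the point $1$.
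Conjugating by $b_{k-1}$, an element of $\gen{T,b_k}\setminus T$ fixes $2^k$ but not $2^k-1$.
Take geodesics $\sigma_i$ converging to $I_k$.
A reduced path in the Bass--Serre tree of the abstract amalgam
\[
\gen{T_i,v}*_{T_i}\gen{T_i,y_{j_i+k}}
\]
then gives a chain of translates of $\sigma_i$.
These have length $(2^k+o(1))s_i$, and consecutive ones have a gap of $o(s_i)$ and an overlap of at most $(1+o(1))s_i$.
By (H4), for almost all $i$ this amalgam embeds in $H$ as the quasiconvex subgroup $M_{k,i}$.
The two factors are conjugate by an element centralizing $T_i$, and they properly contain $T_i$.

Now take $k=12$.
Suppose that for almost all $i$ there is an $x_i\notin M_{12,i}$ such that $M_{12,i}\cap x_iM_{12,i}x_i^{-1}$ is infinite.
An element of infinite order in the intersection gives two bi-infinite chains with the same endpoints.
One consists of $M_{12,i}$-translates of $\sigma_i$, and the other of $x_iM_{12,i}$-translates.
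By (H4), a segment of one follows a segment of the other for a length of at least $2000s_i$.
Multiplying $x_i$ on both sides by elements of $M_{12,i}$, we may assume that these segments are $\sigma_i$ and $x_i\sigma_i$.
Then $x=(x_i)$ acts on the limit tree, and Step 3 gives $x_i\in M_{5,i}$ for almost all $i$.
But $M_{12,i}$ is almost malnormal in $M_{5,i}$, by Lemma~\ref{lem:free} applied modulo $T_i$.
This is a contradiction, so $M=M_{12,i}$ is as required for almost all $i$.
\end{proof}

\section{Engel relations in free products}\label{sec:models}

We now need quotients of $\Z_d*\Z_d$ that keep a prescribed finite set alive and in which the orbit of the generators terminates.
Finite quotients will not do.
An admissible finite group is abelian, and even nilpotent quotients are of no use when $d$ has two prime factors.
We use the groups
\[
Q_n=Q_n(d)=\gen{\,v,y\mid v^d,\ y^d,\ [v,y_n]\,}.
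\]

\begin{prop}\label{prop:models}
There is a constant $p_0\ge5$ such that, for all odd $d\ge p_0$, every $Q_n(d)$ is admissible and its finite subgroups have exponent dividing $d$.
Each non-trivial element of $\Z_d*\Z_d$ survives in $Q_n$ for all large $n$.
\end{prop}

Let $d\ge5$ be odd.
The abelianization of $Q_n$ is $Q_0=\Z_d^2$, so $\gen v$ and $\gen y$ have order $d$ and intersect trivially.
Let $\Lambda_n$ be the graph with an edge from $x\gen v$ to $x\gen y$ for each $x\in Q_n$.
It is simple and bipartite, so it has girth at least $4$.

\begin{lem}\label{lem:complex}
The group $Q_{n+1}$ acts on a $\CAT(-1)$ complex $Y$ made of regular right-angled hyperbolic $d$-gons, transitively on vertices, on edges and on faces.
The respective stabilizers are conjugates of $\gen{v,y_1}\cong Q_n$, of $\gen v$ and of $\gen y$.
The group $\gen v$ fixes its edge pointwise, and $\gen y$ rotates its face.
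Vertex links are copies of $\Lambda_n$, and the incidence graph of edges and faces is $\Lambda_{n+1}$.
\end{lem}

\begin{proof}
With $v_r=y^rvy^{-r}$, we have $Q_{n+1}=\overline W\rtimes\gen y$.
Here $\overline W$ is obtained from the free product of the $\gen{v_r}$ by imposing the relations of $Q_n$ on each pair $(v_r,v_{r+1})$.
So $\overline W$ is the direct limit of a $d$-gon of groups with trivial face group, edge groups $\gen{v_r}$ and vertex groups $Q_n$.
The links are copies of $\Lambda_n$ with edges of length $\pi/2$, so the link condition holds.
The polygon of groups is therefore developable, and its development $Y$ is $\CAT(-1)$ \cite[II.12.28]{bh}.
The element $y$ acts through the rotation of the polygon of groups.
\end{proof}

Two distinct face stabilizers intersect trivially, since a non-trivial rotation of a face fixes only its centre.
A vertex stabilizer is almost malnormal, since an element fixing two vertices fixes the geodesic between them.

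\begin{lem}\label{lem:girth}
Each $Q_n$ is tame, its finite subgroups have exponent dividing $d$, and the girth of $\Lambda_n$ tends to infinity with $n$.
\end{lem}

\begin{proof}
We argue by induction, starting from the abelian group $Q_0$.
The $1$-skeleton of $Y$ is a hyperbolic graph.
A circuit of given length bounds a disc with boundedly many faces, and each edge lies in $d$ faces.
So each edge lies in finitely many circuits of any given length.
Thus $Q_{n+1}$ is hyperbolic relative to $Q_n$ in the sense of Bowditch \cite{bowditch}, and hence is hyperbolic \cite[Corollary 2.41]{osin06}.

A finite subgroup $T$ fixes a point of $Y$, which gives the statement about exponents.
If $\Fix T$ is a single vertex, then the normalizer of $T$ fixes that vertex and induction applies.
Otherwise $T$ is conjugate into $\gen v$ or $\gen y$.
It then embeds in the abelianization, so its normalizer centralizes it.

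Let $\gamma_n$ be the girth of $\Lambda_n$.
A cycle of length $2m$ in $\Lambda_{n+1}$ is a sequence of faces $\Phi_0,\dots,\Phi_m=\Phi_0$, consecutive ones sharing an edge.
Glue $m+1$ polygons along these edges to form a $\CAT(-1)$ strip, which maps to $Y$.
The geodesic in the strip between the first and last centres maps to a closed path, so its image fails to be locally geodesic.
This can only happen at a vertex.
There, the two directions of the geodesic are joined in the link of the strip by a path of length at least $2$ and at most $m$, where link edges are now given length $1$.
This path is immersed in $\Lambda_n$, and its ends are at distance less than $2$ in $\Lambda_n$.
Hence $\gamma_n<m+2$.
So $\gamma_{n+1}\ge2\gamma_n-2$, while $\gamma_0=4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:models}]
A reduced word that dies in $Q_n$ gives a closed path without backtracking in $\Lambda_n$.
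So by Lemma~\ref{lem:girth} only admissibility remains.
Suppose that there are odd $d_i\to\infty$ for which some $Q_n(d_i)$ is not admissible.
Let $G_i$ be the first such group and $Y_i$ its complex, so that the vertex stabilizers are admissible.
Choose conjugate elements $a_i,b_i\in G_i$ whose orbit is bounded and does not terminate.
By Lemma~\ref{lem:tame}, it enters no stabilizer of a vertex or face.

As cusps we take the open discs inscribed in the faces.
The edges have length between $1$ and $2$, and every thick point is within distance $1$ of an edge.
Passing to a subsequence, $s_i=\max_j\lambda(a_i,b_{i,j})$ either tends to infinity or is bounded.

\emph{Case 1: $s_i\to\infty$.}
There is an $\varepsilon>0$, independent of $i$, with the following property.
For each geodesic segment of length $1$ containing a thick point there is a nearby edge, fixed by every element that moves all points of the segment by less than $\varepsilon$.
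Indeed, the segment contains a point $x$ at distance at least $1/4$ from the vertices and at most $2$ from the edges.
For small $\varepsilon$, the ball of radius $3\varepsilon$ about $x$ meets at most one edge.
If an edge comes within $2\varepsilon$ of $x$, then the elements in question preserve it.
If not, they preserve the face containing $x$.
They are then trivial, because a non-trivial rotation moves points this close to the boundary by an amount bounded below independently of $d$.

We deduce that limit trees are rigid.
Suppose that the axes of $f$ and $f'$ share a ray.
Then $[f,f']$ and its conjugates by $f$ and $f'$ are negligible on a common non-cuspidal arc.
So their components lie in a common edge stabilizer.
This is a finite cyclic group, so the three components generate the same subgroup.
Thus $\gen{f_i,f_i'}$ has finite derived subgroup and is abelian.

Next suppose that $z$ reverses a non-cuspidal arc $J$, so that $z^2$ is negligible on $J$.
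If one half of $J$ is not cuspidal, then the $z_i^2$ fix edges converging to an interior point of that half.
So $z_i$ has finite odd order, is a power of $z_i^2$, and fixes the same edge.
This is absurd, as $z$ fixes only the midpoint of $J$.
Hence both halves are cuspidal.
Their cusps are distinct, because cusps are convex and $J$ is not cuspidal.
Then $z_i^2$ stabilizes two faces, so $z_i=1$, which is again absurd.

Now Lemma~\ref{lem:long} applies.
Since $P_i\cap P_i^{a_i}=1$, Lemma~\ref{lem:identity} gives $z_{j+1}^2=1$ for large $j$.
This contradicts the fact that $z_{j+1}$ reverses an arc.

\emph{Case 2: $s_i$ is bounded.}
A point moved at most $r$ by both members of a pair in the orbit has depth at most $r$, since otherwise both would stabilize its cusp.
So we can choose vertices $x_i$ that $a_i$ and $b_i$ move a bounded distance.
By (H5), for each $j$ there is a vertex, at distance from $x_i$ bounded independently of $i$, which $a_i$ and $b_{i,j}$ move a distance bounded independently of $i$ and $j$.

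These statements remain true in the path metric of the $1$-skeleton.
Indeed, a chord of a face of length $l\le r$ joins points at distance at most $C(r)l$ along the boundary, where $C(r)$ does not depend on $d$.
Moreover the girth of the $1$-skeleton tends to infinity.
This is because a short cycle lies in a convex ball containing no centre of a face, and the complement of the centres retracts to the $1$-skeleton.

The ultralimit of the $1$-skeleta, based at $x_i$ and not rescaled, is therefore a simplicial tree.
The group $\gen{a,b}$ acts on it without inversions, and the $\lambda(a,b_j)$ are bounded.
Apply Lemma~\ref{lem:tree} to $(a,b_1)$.
A common fixed vertex is impossible.
In case (a), the commutator $[a,b_j]$ and its conjugates by $a$ and $b_j$ fix a common edge, so $a_i$ and $b_{i,j}$ commute as in Case 1.
In cases (b) and (c), an element $z$ reverses an edge path.
Then $z_i^2$ fixes that path, so $z_i$ has finite odd order and fixes it too.
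Every case is contradictory.
\end{proof}

\begin{cor}\label{cor:models}
Let $M=\gen{T,v}*_T\gen{T,y}$, where the factors are finite abelian groups of odd order in which $T$ has the same index $d\ge p_0$.
Let $N_n$ be the normal closure of $[v,y_n]$ in $M$.
Then $M/N_n$ is admissible, and each non-trivial element of $M$ survives in it for all large $n$.
Two homomorphisms from a finite group to $M$ that become conjugate in $M/N_n$ are conjugate in $M$.
\end{cor}

\begin{proof}
The two factors embed in the finite group $M^{\ab}$, where they intersect in $T$.
As $N_n\le[M,M]$, the group $M/N_n$ is a central extension of $Q_n$ by $T$, and it embeds in $Q_n\times M^{\ab}$.
Tameness and the survival of elements follow from Proposition~\ref{prop:models}.
A bounded orbit terminates in both coordinates, so it terminates.

Finally, a homomorphism from a finite group to $M$ can be conjugated into one of the two factors.
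It is then determined by its composition with $M\to M^{\ab}$.
\end{proof}

\section{Filling preserves admissibility}\label{sec:filling}

Fix $L>1$ with no prime factor less than $p_0$.
Let $H$ be an admissible group in which the order of every torsion element divides a power of $L$.
We consider two kinds of quasiconvex almost malnormal subgroup $M\le H$, with normal subgroups $N_i\vartriangleleft M$.
\begin{description}
\item[Type I] $M=T\times\gen w$ is the maximal virtually cyclic subgroup containing some element of infinite order, and $N_i=\gen{w^{L^i}}$.
\item[Type II] $M=\gen{T,v}*_T\gen{T,y}$ is given by Proposition~\ref{prop:hull}, with $y_k$ renamed $y$, and $N_i$ is the normal closure of $[v,y_i]$ in $M$.
\end{description}
Put $\overline M_i=M/N_i$, and let $H_i$ be the quotient of $H$ by the normal closure of $N_i$.
For both types, $\overline M_i$ is admissible, the orders of its torsion elements divide powers of $L$, and each non-trivial element of $M$ survives for large $i$.
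Both types also have the following property.
\begin{enumerate}
\item[(S)] Homomorphisms from a finite group to $M$ that become conjugate in $\overline M_i$ are conjugate in $M$.
\end{enumerate}
All of this is clear for Type I, and follows from Corollary~\ref{cor:models} for Type II.

The group $H$ is hyperbolic relative to $M$ \cite[Theorem 7.11]{bowditch}.
Let $X$ be the cusped space of Groves and Manning \cite{gm}, formed from a finite generating set that contains generators of $M$.
Its vertices are the pairs $(x,k)$ with $x\in H$ and depth $k\ge0$.
Depth $0$ is the Cayley graph, and $(x,k)$ is joined to $(x,k+1)$.
For $k>0$, the vertices $(x,k)$ and $(x',k)$ are joined when $x^{-1}x'$ is a non-trivial element of $M$ of length at most $2^k$.
The part lying over a coset of $M$ is a \emph{horoball}.
Define $X_i$ in the same way from $H_i$ and $\overline M_i$.
Paths lift along the natural map $X\to X_i$.

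We need the following results of \cite{osin07,gm} and \cite[Proposition 2.3]{agm}.
They are stated in this form, with torsion allowed, in \cite[\S\S2.2--2.3]{gms}.
\begin{enumerate}
\item[(D1)] For large $i$, the group $\overline M_i$ embeds in $H_i$ as an almost malnormal subgroup, and $H_i$ is hyperbolic.
\item[(D2)] There is a $\delta$ such that $X$ and all $X_i$ with $i$ large are $\delta$-hyperbolic. The part of a horoball at depth at least $\delta$ is convex.
\item[(D3)] For large $i$, any given finite subset of $H$ embeds in $H_i$, and any given ball about $1$ in $X$ maps isometrically onto the corresponding ball in $X_i$.
\end{enumerate}
As cusps we take the parts of the horoballs at positive depth.
They satisfy our requirements, by the description of geodesics in \cite[Lemma 3.10]{gm}.
Path lifting shows that the hypothesis of Lemma~\ref{lem:proper} holds.

\begin{lem}\label{lem:roots}
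In Type II, fix $\mu\in M$.
Square roots of the image of $\mu$ in $\overline M_i$ have word length bounded independently of large $i$.
\end{lem}

\begin{proof}
If $\mu$ has finite order, then a square root has odd order and is a power of $\mu$.
Otherwise, by Lemma~\ref{lem:free}, we can choose $k$ such that $\mu$ is not conjugate into the almost malnormal subgroup $M'=\gen{T,v,y_k}$ of $M$.
The groups $\overline M_i$ are obtained by filling $M$ along $M'$, and Corollary~\ref{cor:models} applies to $M'$.
So (D1)--(D3) hold for this filling too.

The element $\mu$ is loxodromic on the cusped space of $(M,M')$.
By (D2), (D3) and (H4), the $\gen\mu$-orbit of $1$ in the filled cusped spaces is a quasi-geodesic with constants independent of large $i$.
A square root of $\mu$ fixes its two endpoints and has half the translation length of $\mu$.
So it moves $1$ a bounded distance, and is the image of an element in a fixed finite subset of $M$.
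\end{proof}

\begin{prop}\label{prop:filling}
For all large $i$, the group $H_i$ is admissible and the order of each of its torsion elements divides a power of $L$.
\end{prop}

\begin{proof}
\emph{Step 1: finite subgroups.}
Let $C$ be an integer that is a sufficiently large multiple of $\delta$.
Let $B\subset H$ be the finite set of elements within distance $3C+2$ of $1$ in $X$.
Take $i$ so large that the products of at most four elements of $B$ embed in $H_i$.

Let $\Theta\le H_i$ be finite.
By (H1), it moves some vertex $(x,k)$ by at most $C$.
Consider the embedding $\varphi\colon\theta\mapsto x^{-1}\theta x$ of $\Theta$.
If $k\le C+1$, then $\varphi(\Theta)$ lies in the image of $B$, so $\varphi$ lifts uniquely to an embedding $\psi\colon\Theta\to H$ with image in $B$.
If $k\ge C+1$, then $\varphi(\Theta)\le\overline M_i$.
If $k=C+1$, then lifting paths inside the horoball shows that $\psi(\Theta)\le M$.
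In particular the statement about orders holds.

\emph{Step 2: normalizers.}
Let $z$ normalize $\Theta$, inducing the automorphism $\alpha$.
Join a vertex given by (H1) to its $z$-translate by a geodesic with vertices $(x_0,k_0),\dots,(x_r,k_r)$.
By (H2), the group $\Theta$ moves each of these by at most $C$.
If all $k_j>C$, then $z$ and $\Theta$ lie in one conjugate of $\overline M_i$, and $\alpha=1$.
Otherwise, continue the path by its $z$-translate and move the starting point, so that $k_0=k_r\le C$ and still $x_r=zx_0$.

Let $\varphi_j$ be the embedding of Step 1 at the $j$-th vertex, and let $\psi_j$ be its lift whenever $k_j\le C+1$.
Let $j<j'$ be consecutive indices at which a lift is defined.
If $j'=j+1$, then $x_j^{-1}x_{j'}$ lifts to $B$, and this lift conjugates $\psi_j$ to $\psi_{j'}$.
If $j'>j+1$, then $k_j=k_{j'}=C+1$ and $x_j^{-1}x_{j'}\in\overline M_i$.
In that case $\psi_j$ and $\psi_{j'}$ take values in $M$, and they are conjugate by (S).
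So $\psi_0$ is conjugate in $H$ to $\psi_r=\psi_0\circ\alpha$.
As $H$ is tame, $\alpha=1$.
Thus $H_i$ is tame.

\emph{Step 3: short orbits.}
Suppose that infinitely many $H_i$ contain conjugate elements $a_i,b_i$ whose orbit is bounded and does not terminate.
Discard the other $i$.
By Lemma~\ref{lem:tame}, these orbits enter no conjugate of $\overline M_i$.
So a point moved at most $r$ by both members of a pair has depth at most $r$.
Let $s_i=\max_j\lambda(a_i,b_{i,j})$, and suppose first that $s_i\le s$ along a subsequence.

After conjugating and passing to a further subsequence, $(a_i,b_i)$ is the image of a fixed pair $(a,b)$ in $H$.
Fix $j$.
By (H5), some point of $X_i$, at distance from $1$ bounded independently of $i$, is moved at most $s+O(\delta)$ by $a_i$ and $b_{i,j}$.
Its depth is at most $s+O(\delta)$.
By (D3) there is such a point for $(a,b_j)$ in $X$.
So $(a,b_j)$ is conjugate to a pair in a finite set that does not depend on $j$.
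The orbit of $(a,b)$ is thus bounded, and it terminates because $H$ is admissible.
Then so do its images, a contradiction.

\emph{Step 4: long orbits.}
We are left with $s_i\to\infty$, where Lemmas~\ref{lem:proper} and~\ref{lem:long} apply.
We drop the index $i$ from group elements.
Let $J$ be the cuspidal arc, $U$ the corresponding horoball and $P$ its stabilizer.
Thus $a\notin P$, while $z_j,\dots,z_{j+3}$ lie in $P$ and reverse $J$, for a fixed large $j$.

Consider Type I.
The finite group $P\cap P^a$ moves sufficiently deep vertices of both $U$ and $a^{-1}U$ by at most $1$.
By (H2) it moves a thick point by $O(\delta)$, so its order is bounded independently of $i$.
As $P$ is abelian, Lemma~\ref{lem:identity} shows that $z_{j+1}$ has bounded order.
So it cannot reverse $J$.

Consider Type II.
Let $e$ and $e'$ be vertices of $U$ nearest to $a^{-1}U$ and to $aU$ respectively, and put $D=d(U,aU)$.
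Equation \eqref{eq:z} gives $az_ja=z_{j+1}a^{-1}z_j$, and hence
\[
d(a^{-1}U,z_jaU)=D=d(aU,z_{j+1}a^{-1}U).
\]
Thus $U$, $a^{-1}U$ and $z_jaU$ are pairwise at distance $D$.
Horoballs are uniformly quasiconvex and have uniformly bounded projections to one another.
If $d(e,z_je')$ were large, then a geodesic from $a^{-1}U$ to $z_jaU$ would pass near both $e$ and $z_je'$, and would have length more than $2D$.
So $d(e,z_je')$ is bounded independently of $i$.
The same holds for $d(e,z_{j+1}e')$, and by the second equality for $d(e',z_{j+1}e)$.
Hence $z_{j+1}^2$ moves $e$ a bounded distance.

Conjugate so that $e=1$ and $P=\overline M_i$.
By the convexity in (D2), the word length of $z_{j+1}^2$ in $\overline M_i$ is bounded.
By Lemma~\ref{lem:roots}, the element $z_{j+1}$ also moves $e$ a bounded distance.
On the other hand, a geodesic from $U$ to $a^{-1}U$ passes near the thick point $e$.
So $e$ converges to the common endpoint of the cuspidal arcs $J$ and $a^{-1}J$.
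This endpoint is moved by $z_{j+1}$, a contradiction.
\end{proof}

It remains to keep one orbit alive.
The right condition is a little stronger than failing to terminate.

\begin{defn}
Let $g\neq1$ and $h$ have finite order.
The orbit of $(g,h)$ is \emph{persistent} if the set $\{h_j^{-1}th_j:j\ge0\}$ is infinite for every $t\ne1$ of finite order.
\end{defn}

A persistent orbit does not terminate, as we see by taking $t=g$.

\begin{prop}\label{prop:persist}
Suppose that the orbit of $(g,h)$ in $H$ is persistent.
In Type II, suppose also that $g$ is not conjugate into $\gen v$.
Then the orbit of $(g,h)$ in $H_i$ is persistent for all large $i$.
\end{prop}

\begin{proof}
The orbit enters no conjugate of $M$.
In Type I this is because $M$ is abelian.
In Type II with $T\ne1$, a conjugate of $T$ would centralize all but finitely many $h_j$.
In Type II with $T=1$, every torsion element of $M$ is conjugate in $H$ into $\gen v$.

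As $H$ is admissible, the orbit is unbounded.
So the joint displacements $\lambda(g,h_j)$ in $X$ are unbounded, by the remark on depth in Step 3 above.
After discarding initial terms, we find a point $o\in X$ satisfying \eqref{eq:base}.
By (D3) its image satisfies \eqref{eq:base} in $X_i$ for large $i$.
Hence Lemma~\ref{lem:ray} describes the points $o_j=h_jo$ in $X_i$.

Suppose that for infinitely many $i$ some $t_i\neq1$ of finite order has only finitely many conjugates $h_j^{-1}t_ih_j$.
For fixed $i$, the finite group $\gen{t_i}$ then moves the points $o_j$ by bounded amounts.
By Lemma~\ref{lem:ray} and (H2), we can choose $n\ge i+2$ such that it moves $o_n$ and $o_{n+1}$ by $O(\delta)$.
Let $t_i'$ be the conjugate of $t_i$ by $h_ng$.
Then $\gen{t_i'}$ moves $g^{-1}o$ and $h_n^{-1}o$ by $O(\delta)$.
By (H3) and Lemma~\ref{lem:ray}, the geodesic $[o,h_n^{-1}o]$ passes within $O(\delta)$ of $o_0,\dots,o_{n-2}$.
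So $\gen{t_i'}$ moves each of $o,o_0,\dots,o_i$ by $O(\delta)$.

In particular $\gen{t_i'}$ lies in the image of a fixed finite subset of $H$, and lifts as in Step 1 above.
Along a subsequence, $t_i'$ is the image of one element $t\ne1$ of finite order.
By (D3), this element moves every $h_jo$ by $O(\delta)$ in $X$.
The action on $X$ is proper, so the set of conjugates $h_j^{-1}th_j$ is finite.
This contradicts persistence in $H$.
\end{proof}

\section{The Engel property is not detectable}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $F$ is tame, and we apply Lemma~\ref{lem:tree} to its Bass--Serre tree, which has trivial edge stabilizers.
Elements with a common fixed point commute.
So do elements whose axes share a ray.
An element reversing an arc would be an involution.
Hence $F$ is admissible.

The bridges from $\Fix g$ to $\Fix h_j$ form a ray.
An element $t$ of finite order with finitely many conjugates $h_j^{-1}th_j$ moves the points $\Fix h_j$ by bounded amounts.
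It therefore fixes a subray and is trivial.
So the orbit of $(g,h)$ is persistent.

We construct a sequence of quotients $F\to H^{(1)}\to H^{(2)}\to\cdots$, each with the following properties.
It is admissible, and the orders of its torsion elements divide powers of $L$.
The map $\pi$ factors through it, the element $f$ survives, and the orbit of $(g,h)$ is persistent.
Enumerate the pairs $(u,v)\in F\times F$, and treat each in turn as follows.

If $v$ has infinite order in the current group, perform a filling of Type I along the maximal virtually cyclic subgroup containing it.
This makes the order of $v$ finite.
Next suppose that $\pi(g)\notin\gen{\pi(v)}$ and that the orbit of $(v,v^u)$ does not terminate.
Then it is unbounded, so Proposition~\ref{prop:hull} provides a filling of Type II after which it terminates.
Note that $g$ is not conjugate into $\gen v$.
In both fillings $N_i\le\ker\pi$.
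So all the properties are preserved when $i$ is large, by (D3) and Propositions~\ref{prop:filling} and~\ref{prop:persist}.

Let $G$ be the direct limit.
Statement (1) is clear, and (2) follows from Lemma~\ref{lem:engel}.
A relation holds in $G$ only if it holds at a finite stage.
So $f\ne1$ in $G$, and the orbit of $(g,h)$ does not terminate.
As $h_1=g^{h^{-1}}$, Lemma~\ref{lem:engel} gives $E_k(h^{-1},g)\neq1$ for all $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Take $L=mn$ in Theorem~\ref{thm:main}.
The image $\pi(G^m)$ is the subgroup of $m$-th powers in $\Z_L^2$, which does not contain $\pi(g)$.
So every element of $G^m$ is left Engel, and likewise for $G^n$.
But $g$ is not.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
The first statement follows from Theorem~\ref{thm:power}, since $G=G^mG^n$.
For the second, take $L=p$ and use the preimages under $\pi$ of $\gen{\pi(h)}$ and $\gen{\pi(gh)}$.
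\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
Take $L=pq$ for distinct primes $p,q\ge p_0$.
Put $a=g^q$ and $b=h^p$, and apply Theorem~\ref{thm:main} with $f=[a,b]$.
Then $K=\gen{a,b}\le G$ is non-abelian, and $K^p$ and $K^q$ are Engel.

In a finite quotient of $K$, these two power subgroups are nilpotent by Zorn's Theorem \cite[12.3.4]{robinson}.
So the quotient is nilpotent \cite[Proposition 3.2]{gardam}.
It is generated by two elements of coprime orders, so it is abelian.
Thus $K'$ lies in every subgroup of finite index in $K$.
It has finite index itself, so it is finitely generated, non-trivial, and has no proper subgroup of finite index.
It is also periodic and Engel, as it lies in $\ker\pi$.
Its quotient by a maximal normal subgroup is the required group.
\end{proof}

\section{Open problems}\label{sec:problems}

The constant $p_0$ comes from a limiting argument, and we have not estimated it.
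The absence of involutions is used throughout, so the first question will need more than better estimates.

\begin{qn}
Is there a group $G$ that is not Engel although $G^2$ and $G^3$ are?
\end{qn}

Our method also depends on making every element have finite order, and it gives no control over residual finiteness in the $p$-group case.

\begin{qn}
Is a torsion-free product of two normal Engel subgroups Engel?
Is a residually finite one?
\end{qn}

Finally, the length of the Engel commutators that we kill grows at each step.
The next question is related to Gardam's \cite[Question 4]{gardam}, which asks for the same $k$ in the conclusion when the factors are coprime power subgroups.

\begin{qn}
Is the product of two normal $k$-Engel subgroups always an Engel group?
\end{qn}

\end{document}
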